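# Affine Springer fibres and braid varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every complex semisimple group, we prove that the space of integral conjugates of a topologically nilpotent regular semisimple loop is homotopy equivalent to a braid variety. The equivalence matches closures of nilpotent orbits with closures of unipotent classes. It explains uniformly why Lusztig's map from elliptic Weyl group classes to unipotent classes can be read off from affine Springer fibres. It also shows that the homotopy type of these fibres is constant on root valuation strata. Combined with known Lefschetz theorems, it gives the Oblomkov–Rasmussen–Shende conjecture, for Betti numbers and in lowest $a$-degree, for all unibranch plane curve singularities.

## 1. Introduction

Lusztig [L1] defined a map $\Phi$ from conjugacy classes of a Weyl group to unipotent classes. If $w$ has minimal length in an elliptic class $C$, then $\Phi(C)$ is the unique minimal unipotent class meeting $BwB$. In [L2] he constructed a section of $\Phi$ and predicted that it is the Kazhdan–Lusztig map, which is defined using the loop Lie algebra. Yun [Yun] proved this by a case-by-case comparison. We show that a homotopy equivalence lies behind this link between Bruhat cells and loops.

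Let $G$ be a connected complex semisimple group, with $T\subset B$, Weyl group $W$ and flag variety $\mathcal B$. Let $U$ be the unipotent radical of $B$ and $\mathfrak n=\operatorname{Lie}U$. Fix a maximal compact subgroup $K$ with maximal torus $T_c=T\cap K$. Let $\chi:\mathfrak g\to\mathfrak c=\mathfrak t/W$ be the adjoint quotient and $\mathcal N$ the nilpotent cone.

Let $\gamma\in\mathfrak g[[t]]$ be regular semisimple over $\mathbb C((t))$, with $\gamma(0)\in\mathcal N$. Put $a=\chi(\gamma)$ and
$$Y=\{A\in\mathfrak g[[t]]:\chi(A)=a\},$$
with the topology of coefficientwise convergence. This is the space of integral conjugates of $\gamma$. On a small circle, a long truncation of $a$ traces a braid. Section 2 represents it by a positive word $\beta=\tilde w_1\cdots\tilde w_\ell$ with $w_j\in W$. The braid variety is
$$X=\{(m,F_0,\dots,F_\ell)\in G\times\mathcal B^{\ell+1}:\ m\text{ unipotent},\ \operatorname{pos}(F_{j-1},F_j)=w_j,\ F_\ell=mF_0\}.$$
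Throughout, $Z\subset\mathcal N$ is a closed subvariety stable under $B$ and scaling, such as $0$, $\mathfrak n$ or an orbit closure. Define $Y(Z)\subset Y$ by $A(0)\in Z$, and $X(Z)\subset X$ by $\log m\in Z$.

**Theorem A.** *There is a continuous $K$-equivariant map $S:Y\to X$ such that the element $m$ in $S(A)$ satisfies $\log m\in2\pi i\,\mathbb R_{>0}A(0)$, and $S:Y(Z)\to X(Z)$ is a homotopy equivalence for every $Z$.*

Let $\mathrm{Gr}_\gamma$ and $\mathrm{Fl}_\gamma$ be the affine Springer fibres, and $L_\gamma$ the centralizer of $\gamma$ in $G(\mathbb C((t)))$. Let $\tilde X$ be the pullback to $X$ of the Springer resolution. A subscript $h$ denotes a homotopy quotient.

**Theorem B.** *(i) There are weak equivalences $(\mathrm{Gr}_\gamma)_{hL_\gamma}\simeq X_{hG}$ and $(\mathrm{Fl}_\gamma)_{hL_\gamma}\simeq\tilde X_{hG}$. The second respects the Springer actions of $W$ on rational cohomology.*

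*(ii) The homotopy types of $\mathrm{Gr}_\gamma$ and $\mathrm{Fl}_\gamma$ depend only on the root valuation stratum of $\gamma$.*

The *reduction types* of $\gamma$ are the orbits of the elements $A(0)$, for $A\in Y$.

**Theorem C.** *The exponential identifies the minimal reduction types of $\gamma$ with the minimal unipotent classes meeting $Bw_1B\cdots Bw_\ell B$. If $\gamma$ has elliptic type $C$ and the smallest possible root valuations, this product can be taken to be $BwB$ with $w$ of minimal length in $C$. The minimal reduction type is then $\log\Phi(C)$.*

Now let $C_0$ be a singular unibranch plane curve germ, with punctual Hilbert schemes $C_0^{[l]}$. Let $\bar J$ be the compactified Jacobian of a rational curve whose only singularity is $C_0$, and let $P$ be the perverse filtration on its cohomology [MY]. The link of $C_0$ is the closure of a braid $\beta$ as above, for $G=PGL_d$. Let $\mathcal M$ be the variety $X(0)/G$ attached to $\beta$ times the full twist.

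**Theorem D.** *The varieties $\bar J$ and $\mathcal M$ are homotopy equivalent. Moreover $\dim\operatorname{Gr}^P_iH^k(\bar J)=\dim\operatorname{Gr}^W_{2i}H^k(\mathcal M)$, and*
$$\sum_{l,k}q^ls^k\dim H^k(C_0^{[l]})=\frac1{1-q}\sum_{i,k}q^is^k\dim\operatorname{Gr}^W_{2i}H^k(\mathcal M).$$

By [Tr] and [GHMN], the right side is, after the standard regrading, the Poincaré series of the lowest $a$-degree of the Khovanov–Rozansky homology of the link. So this is the lowest $a$-degree of the conjecture of [ORS], in its Betti number form.

**Previous results.** An equivalence of this kind was predicted by Shende–Treumann–Zaslow [STZ] for plane curves, and by Trinh [Tr] for periodic braids in all types. For homogeneous $\gamma$, the corresponding non-abelian Hodge moduli spaces were constructed in [BBMY]. The unipotent classes that occur for isoclinic braids were determined in [KW]. Theorem A needs no homogeneity.

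The cohomological form of Theorem B(ii) was conjectured by Goresky–Kottwitz–MacPherson [GKM]. Chen [Ch] has announced it for $GL_d$, and an analogue for braid varieties is proved in [JKLT]. The last sentence of Theorem C is due to Yun. Its uniform proof and the statement for arbitrary $\gamma$ are new. The Euler characteristic specialization of the formula in Theorem D is due to Maulik [Ma]. The refined formula was known for special families; see [KT].

**Scope.** We do not reprove Lusztig's theorem that the minimal class meeting $BwB$ is unique. In Theorem D we compare dimensions, not the filtrations themselves. We do not prove purity, which would convert our Betti numbers into the virtual ones used in [ORS].

**Method.** The map $S$ records the asymptotic flags of the equation $g^{-1}dg=RA\,dt/t$ for large $R$. Its inverse comes from Iwasawa factorization in the loop group. The geometric picture of the limit $R\to\infty$ is inspired by [KNPS].

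## 2. Arcs, walls and flags

### Finite determinacy

We use Tougeron's form of Newton's method. Let $\chi_i$ be basic invariants and $M=(\langle\nabla\chi_i,\nabla\chi_j\rangle)$. Then $\Delta=\det M$ is the discriminant. Substituting $b=\Delta\operatorname{adj}(M)v$ gives
$$\chi\Big(\xi+\sum b_i\nabla\chi_i(\xi)\Big)=\chi(\xi)+\Delta(\xi)^2\big(v+O(v^2)\big),$$
with coefficients that are invariant polynomials in $\xi$. Solving for $v$ gives an equivariant holomorphic map $\Gamma$, defined near $\mathfrak g\times0\subset\mathfrak g\times\mathfrak c$, with
$$\Gamma(\xi,0)=\xi,\qquad\chi(\Gamma(\xi,q))=\chi(\xi)+\Delta(\xi)^2q.$$

Fix $N>2\operatorname{val}\Delta(\gamma)$ and let $Y^N=\{A:\chi(A)\equiv a\bmod t^N\}$. The formula
$$A\mapsto\Gamma\big(A,\ s(a-\chi(A))/\Delta(A)^2\big),\qquad0\le s\le1,\tag{1}$$
is a strong deformation retraction of $Y^N$ onto $Y$. Scaling the terms of degree $\ge N$ to zero retracts $Y^N$ onto the affine variety $J$ of its polynomials of degree $<N$. Both homotopies are $K$-equivariant and fix $A(0)$. We may therefore assume that $a$ is a polynomial.

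Let $\iota:J\to Y$ be the endpoint of (1). Let $Y_r\subset Y$ consist of the series convergent on $|t|<r$, with the compact-open topology. The two homotopies keep a compact family of convergent series convergent on a common disc. Hence, for every compact polyhedron $Q$, the map $\iota$ induces a bijection of homotopy sets
$$[Q,J(Z)]=\varinjlim_{r\to0}\,[Q,Y_r(Z)].\tag{2}$$

### Walls

Write $t=e^z$ and $z=x+iy$. Lift $a$ to
$$\lambda(z)=\sum_{k\ge1}\lambda_ke^{kz/d}\in\mathfrak t,\qquad\lambda(z+2\pi i)=w\lambda(z),$$
where $w\in W$ has order $d$. The class of $w$ is the type of $\gamma$. Fix a lift $\dot w\in K$, and put $\Lambda(z)=\int_{-\infty}^z\lambda$. For a root $\alpha$, let $k_\alpha$ be the least $k$ with $\alpha(\lambda_k)\ne0$. Let $\mathfrak a=i\operatorname{Lie}T_c$, and let $\operatorname{Re}:\mathfrak t\to\mathfrak a$ be the real part.

**Lemma 1.** *After rescaling $t$, the following holds on $x\le0$. The element $\lambda(z)$ is regular. The set where $\operatorname{Re}\Lambda$ is not regular is a union of analytic graphs $y=y_j(x)$, $j\in\mathbb Z$, with $y_j<y_{j+1}$ and $y_{j+\ell}=y_j+2\pi$. On the sector $\Sigma_j=\{y_j<y<y_{j+1}\}$, the function $\operatorname{Re}\Lambda$ lies in an open chamber $\mathcal C_j$. Along each **ray***
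$$y=(1-\sigma)y_j(x)+\sigma y_{j+1}(x),\qquad0<\sigma<1,$$
*its derivative with respect to $x$ also lies in $\mathcal C_j$.*

*Proof.* Put $\rho=e^{x/d}$. Then $\operatorname{Re}\alpha\Lambda=\rho^{k_\alpha}f_\alpha(\rho,y)$, where $f_\alpha$ is analytic and periodic in $y$. The function $f_\alpha(0,y)$ has simple zeros, spaced $\pi d/k_\alpha$ apart. So the zeros of $f_\alpha$ form graphs analytic in $\rho$. For small $\rho>0$, any two such graphs coincide or are disjoint. This gives the $y_j$.

Near $\{0\}\times[y_j(-\infty),y_{j+1}(-\infty)]$, the function $f_\alpha$ is a unit times finitely many factors $y-y_k$. On a ray,
$$|y-y_k|=(1-\sigma)|y_j-y_k|+\sigma|y_{j+1}-y_k|.$$
Each function $f=|y_i-y_k|$ is nonnegative and analytic in $\rho\ge0$, so $\rho f'\ge-C\rho f$. Therefore
$$\rho\,\tfrac{d}{d\rho}\log|\operatorname{Re}\alpha\Lambda|\ge k_\alpha-C'\rho>0$$
for small $\rho$, uniformly in $\sigma$. ∎

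Let $B_j=TU_j$ be the Borel subgroup for which $\mathcal C_j$ is dominant, and define $w_j=\operatorname{pos}(B_{j-1},B_j)$. For $x\ll0$, the loops $\lambda$ and $\Lambda$ are linearly homotopic through regular elements, and every $\arg\alpha\Lambda$ increases with $y$. So $\beta=\tilde w_1\cdots\tilde w_\ell$ represents the braid of $a$. Let $\Omega_j$ be the union of $\Sigma_{j-1}$, $\Sigma_j$ and the wall between them.

### Frames

For $p=(m,F_\bullet)\in X$ and $1\le j\le\ell$, there is $h_j\in K\cdot(U_j\cap U_{j-1}^{\rm op})$ with
$$h_j(B_{j-1},B_j)=(F_{j-1},F_j).$$
The coset $h_jT_c$ is unique, and it depends continuously and semialgebraically on $p$. Extend by $F_{j+\ell}=mF_j$ and $h_{j+\ell}=mh_j\dot w^{-1}$. Then $h_j^{-1}h_{j+1}\in B_j$. Hence, for $z\in\bar\Sigma_j$, the element $e^{-R\Lambda(z)}h_j^{-1}h_{j+1}e^{R\Lambda(z)}$ stays bounded as $R\to\infty$.

Regard $X$ as a subset of $G\times\mathcal B^\ell$ by omitting $F_0=m^{-1}F_\ell$. Let $X'$ be defined like $X$, but with $m\in G$ arbitrary.

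**Lemma 2.** *The projection $X'\to G$ is smooth.*

*Proof.* Fix $m$. We show that the map $\mathcal B^\ell\to(\mathcal B^2)^\ell$ given by the pairs $(F_{j-1},F_j)$ is transverse to the product of the orbits indexed by the $w_j$.

The conormal space of an orbit at $(F,F')$ consists of the pairs $(-\xi,\xi)$ with $\xi$ in both nilradicals. So a failure of transversality gives $\xi\ne0$, fixed by $m$ and lying in the nilradical of every $F_j$. On $\Omega_j$ put
$$\phi(z)=\lim_{R\to\infty}R^{-1}\log\big|\operatorname{Ad}(h_je^{R\Lambda(z)})^{-1}\xi\big|.$$
These functions agree on overlaps and define a $2\pi i$-periodic function. On $\Omega_j$ it is a maximum of functions $-\operatorname{Re}\alpha\Lambda$, with $\alpha$ a root of $U_{j-1}\cap U_j$. Thus $\phi$ is subharmonic and nonpositive on the punctured disc. It is negative on the sectors and tends to $0$ at the puncture. This contradicts the maximum principle. ∎

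Embed $\mathcal B$ as an adjoint orbit of $K$. By Lemma 2, projection to the nearest point in the fibre over $m$ defines a continuous retraction $\Pi$ onto $X'$ of an open neighbourhood of $X'$ in $G\times\mathcal B^\ell$. The neighbourhood can be chosen so that $\Pi$ is semialgebraic and $K$-equivariant. The map $\Pi$ preserves $m$.

## 3. Asymptotic conventions

We consider sequences of objects accompanied by a real parameter $R\to\infty$. We suppress the index and pass to subsequences freely.

A *family* is a choice, for each large $R$, of a continuous map from a fixed compact space. No continuity in $R$ is required. A family has a property if every sequence drawn from it does. Estimates proved for all sequences therefore hold uniformly in families.

Let $o$ be the base point of the nonpositively curved space $G/K$. Write $g\approx g'$ if $\operatorname{dist}(go,g'o)=o(R)$, and use the same notation for points of $G/K$. Call $g$ *small* if $g\approx1$. Equivalently, its norm in every representation is $e^{o(R)}$. Norms are always $K$-invariant Hermitian norms.

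For functions of $z$, the relation $\approx$ is meant locally uniformly. All our maps to $G/K$ are locally $O(R)$-Lipschitz, so it suffices to check it on a dense set.

Below, $V$ ranges over a finite set of irreducible representations whose highest weights are regular and span $\mathfrak a^*$. If $g=k_1e^Hk_2$ with $k_i\in K$ and $H\in\mathfrak a$ regular dominant, write $[g]=k_1B\in\mathcal B$.

**Lemma 3.** *Let $B'=TU'$ be a Borel subgroup, let $H\in\mathfrak a$ be $B'$-dominant, and let $h$ be small. Let $v\in V$ be a unit $B'$-highest vector, of weight $\mu$.*

*(a) If $b\in B'$ is small, then $be^{RH}\approx e^{RH}$.*

*(b) If $n\in U'^{\rm op}$ and $|nv|\le e^{o(R)}$, then $n$ is small.*

*(c) If $\|g\|\le e^{R\mu(H)+o(R)}$ and $|g^{-1}hv|\le e^{-R\mu(H)+o(R)}$ for all $V$, then $g\approx he^{RH}$.*

*(d) If $H$ is regular and $g\approx he^{RH}$, then $[g]$ is within $e^{-\varepsilon R}$ of $hB'$ for large $R$, where $\varepsilon=\frac12\min_\alpha|\alpha(H)|$.*

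*Proof.* (a) Conjugation by $e^{-RH}$ does not increase the matrix entries of $b$.

(b) The orbit map $n\mapsto nv$ is a closed embedding, so the entries of $n$ are polynomials in $nv$.

(c) We may assume $h=1$. Write $g=e^{H'}nk$ with $H'\in\mathfrak a$, $n\in U'$ and $k\in K$. Then
$$|g^{-1}v|=e^{-\mu(H')},\qquad\|g\|\ge e^{\mu(H')}|n^*v|\ge e^{\mu(H')}.$$
So $H'=RH+o(R)$, and $n$ is small by (b).

(d) Write $g=he^{RH}h'$ with $h'$ small. Then $e^{-R\mu(H)}g$ is within $e^{-2\varepsilon R+o(R)}$ of a rank one operator with image $\mathbb Chv$ and norm $e^{o(R)}$. The line corresponding to $[g]$ is the image of the vector most expanded by $g$. The claim follows. ∎

Put $|p|=\|m\|+\sum_{j=1}^\ell\|h_j\|$, in a faithful representation. This is a proper continuous semialgebraic function on $X$. Call $p$ *small* if $|p|=e^{o(R)}$. Continuous semialgebraic functions on $G$ grow at most polynomially. So $p$ is small as soon as $m$ is small and each pair $(F_{j-1},F_j)$ is a translate of $(B_{j-1},B_j)$ by some small element.

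**Lemma 4.** *There is a constant $\kappa$ with the following property. Let $m$ be small and unipotent. Suppose that, for $1\le j\le\ell$, the pair $(F_{j-1},F_j)$ is within $e^{-\varepsilon R}$ of $h'_j(B_{j-1},B_j)$ with $h'_j$ small, where $F_0=m^{-1}F_\ell$. Then for large $R$ the point $\Pi(m,F)$ is defined and small, and its flags $F_1,\dots,F_\ell$ have moved by at most $e^{-\varepsilon R/\kappa}$.*

*Proof.* Given $L\ge1$, consider all data with $\|m\|,\|h'_j\|\le L$ and errors at most $\eta$. By compactness, for some $\eta\in(0,1]$ the following holds for all such data: $\Pi$ is defined, it moves the flags by at most $1/L$, and the new pairs are translates of $(B_{j-1},B_j)$ by elements of norm at most $2L$.

The supremum of these $\eta$ is a positive semialgebraic function of $L$. So it exceeds $L^{-\kappa}$ for some $\kappa$ and all large $L$. Take $L=e^{\varepsilon R/\kappa}$. ∎

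**The model map.** Fix a smooth function $\theta:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. For $z\in\bar\Sigma_j$ with ray parameter $\sigma$, let $u_p(z)$ be the point at fraction $\theta(\sigma)$ of the geodesic from $h_je^{R\Lambda(z)}o$ to $h_{j+1}e^{R\Lambda(z)}o$.

The map $u_p$ is smooth, depends continuously on $p$, and satisfies $u_p(z+2\pi i)=mu_p(z)$. If $p$ is small, Lemma 3(a) and convexity of distance show that $u_p$ is locally $O(R)$-Lipschitz and
$$u_p\approx h_je^{R\Lambda}o\quad\text{on }\bar\Omega_j.\tag{3}$$

Call a sequence of holomorphic maps $A:\{|t|<r\}\to\mathfrak g$, with $r\le1$, *admissible* if it is locally bounded, $A(0)\in\mathcal N$, and $\chi(A)\to a$.

**Lemma 5.** *On a smaller disc and for large $R$, an admissible family with $A(0)\in Z$ is homotopic, through an admissible family with $A(0)\in Z$, to a family in $Y(Z)$. The homotopy fixes the members that already lie in $Y$.*

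*Proof.* The truncations modulo $t^N$ are bounded and approach $J(Z)$. The variety $J(Z)$ is a strong deformation retract of a neighbourhood in $Z\times\mathfrak g^{N-1}$. Apply this retraction and keep the higher terms. This changes $A$ by $o(1)$ and puts it in $Y^N$.

By Hurwitz's theorem, $\Delta(A)$ now vanishes only at $0$ on a smaller disc. There $(a-\chi(A))/\Delta(A)^2$ is holomorphic, and it tends to $0$ by the maximum principle. Apply (1). ∎

## 4. From arcs to flags

Let $A$ be admissible on $x<x_0$. Since $A(0)$ is nilpotent, the equation $g^{-1}g'=RA(e^z)$ has a unique solution of the form
$$g=g_A=e^{RA(0)z}f(e^z),\qquad f\text{ holomorphic},\quad f(0)=1.$$
It depends continuously on $A$ and $R$. Its monodromy $m=e^{2\pi iRA(0)}$ is small.

**Lemma 6.** *There are $C,\eta>0$ with $\limsup R^{-1}\operatorname{dist}(o,g(z)o)\le Ce^{\eta x}$ for $x\le x_0-1$.*

*Proof.* The coefficients of $f$ satisfy
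$$(k+R\operatorname{ad}A(0))f_k=R\sum_{i\ge1}f_{k-i}A_i.$$
By nilpotence, the operator on the left has an inverse bounded by a fixed power of $R$. So for some constant $M_0$, the norm of $g$ is polynomially bounded in $R$ at $z=-M_0\log R+iy$.

After conjugating by $K$, assume $A(0)\in\mathfrak n$. Choose $H\in\mathfrak a$ with $0<\alpha(H)<1$ for all positive roots. Then $\operatorname{Ad}(e^{zH})A(e^z)=O(e^{\eta x})$ for some $\eta>0$. The logarithmic derivative of $ge^{-zH}$ is $R\operatorname{Ad}(e^{zH})A-H$. Integrating it horizontally gives $\operatorname{dist}(o,g(z)o)\le CRe^{\eta x}+O(\log R)$. ∎

**Lemma 7.** *(a) Each point $z_0$ has a neighbourhood, depending only on $\lambda$ and $x_0$, on which $g\approx he^{R\Lambda}$ along a subsequence, for some sequence $h\in G$.*

*(b) Whenever $g\approx he^{R\Lambda}$ on an open set, $\operatorname{Ad}(g^{-1}h)\lambda-A\to0$ locally uniformly there.*

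*Proof.* (a) Pass to a subsequence with $A\to A_\infty$. On the half-plane, write $A_\infty=\operatorname{Ad}(c)\lambda$ with $c$ holomorphic. Then $\tilde g=gc$ has logarithmic derivative $R(\lambda+o(1))$.

Choose $\zeta\in\mathbb C$ with $\operatorname{Re}(\zeta\lambda(z_0))$ regular. The vector fields $\pm\zeta\lambda(z_0)$ on $\mathcal B$ have opposite attracting fixed points $B^\pm$. Choose small coordinate balls about $B^\pm$ on whose boundaries these fields point strictly inward.

Take a small thin rhombus with tips $z_\pm=z_0\pm\epsilon\zeta$. Each of its points is reached from $z_\pm$ by a segment with direction near $\mp\zeta$. Hence, for large $R$, the flags $\tilde g(z)^{-1}\tilde g(z_\pm)B^\pm$ stay in the balls. They are holomorphic in $z$, so they equal $c_1(z)B^\pm$ for a holomorphic map $c_1$ close to $1$.

It follows that $\tilde gc_1=h\tau(z)$, with $h$ constant and $\tau(z)\in T$. By Cauchy's estimate,
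$$R^{-1}\tau^{-1}\tau'=\operatorname{Ad}(c_1^{-1})\lambda+o(1).$$
The left side lies in $\mathfrak t$, is close to $\lambda$, and has invariants tending to $a$. So it tends to $\lambda$. Integrating, and absorbing a constant into $h$, proves (a).

(b) The displayed equation proves (b) for the element just constructed, which we now call $h_0$. For any other $h$, the function $\psi=e^{-R\Lambda}h_0^{-1}he^{R\Lambda}$ is small. Its entries are constants times $e^{R(\nu-\mu)\Lambda}$, for weights $\mu,\nu$.

If $(\nu-\mu)\Lambda$ is nonconstant, its real part has no local maximum, so the entry decays exponentially on compact subsets. The remaining part of $\psi$ commutes with $\lambda$. Thus $\operatorname{Ad}(\psi)\lambda-\lambda$ decays exponentially. Now apply the small element $g^{-1}h_0e^{R\Lambda}$. ∎

**Proposition 8.** *In Lemma 7(a), shrink the neighbourhood $D$ so that it lies in $\Sigma_j$, or in $\Omega_j$ if $z_0$ is on the $j$-th wall. Then $h$ can be chosen small, and so that $g\approx he^{R\Lambda}$ also holds along every ray from $x=-\infty$ up to a point of $D$.*

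*Proof.* Let $v_j\in V$ be a unit $B_j$-highest vector, of weight $\mu_j$. We first show that, if $z'$ precedes $z$ on a ray of $\Sigma_j$, then
$$\log\|g(z')^{-1}g(z)\|=R\operatorname{Re}\mu_j(\Lambda(z)-\Lambda(z'))+o(R).\tag{4}$$
Fix $z'$. Let $\phi(z)$ be a subsequential limit of $R^{-1}\log\|g(z')^{-1}g(z)\|-\operatorname{Re}\mu_j(\Lambda(z)-\Lambda(z'))$. By Lemma 7(a), locally
$$\phi=\max_\nu\big(c_\nu+\operatorname{Re}(\nu-\mu_j)\Lambda\big),\tag{5}$$
where $\nu$ runs over the weights of $V$ and the $c_\nu$ are constants. By Lemma 1, the term $\nu=\mu_j$ is constant along the ray, and all other terms strictly decrease.

Lemma 7(a) at $z'$ shows that $\phi=0$ just after $z'$. If an expression (5) vanishes on an interval of the ray, then $c_{\mu_j}=0$ and the other terms are negative from the end of that interval on. So the vanishing continues along the ray. This proves (4).

Let $z'$ tend to $x=-\infty$ and use Lemma 6. We obtain
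$$\log\|g(z)\|=R\operatorname{Re}\mu_j\Lambda(z)+o(R)\quad\text{on }\Sigma_j.\tag{6}$$

Now let $g\approx he^{R\Lambda}$ on $D$, and let $\Sigma_i$ meet $D$. By (6), the expression (5) for the index $i$, with $c_\nu=\lim R^{-1}\log\|h|_{V_\nu}\|$, vanishes on $D\cap\Sigma_i$. Hence $|hv_i|=e^{o(R)}$.

Write $h=ke^Hn$ with $k\in K$, $H\in\mathfrak a$ and $n\in U_j$. The case $i=j$ gives $H=o(R)$. If $D\subset\Sigma_j$, put $h^\circ=ke^H$. Otherwise write $n=n'n''$, with $n'\in U_j\cap U_{j-1}^{\rm op}$ and $n''\in U_j\cap U_{j-1}$. The case $i=j-1$ and Lemma 3(b) show that $n'$ is small. Put $h^\circ=ke^Hn'$.

In both cases $h^\circ$ is small and $h^\circ v_i=hv_i$. For $z\in D\cap\Sigma_i$ and $z'$ at or before $z$ on its ray, (4) gives
$$|g(z')^{-1}h^\circ v_i|\le\|g(z')^{-1}g(z)\|\,|g(z)^{-1}hv_i|\le e^{-R\operatorname{Re}\mu_i\Lambda(z')+o(R)}.$$
By (6) and Lemma 3(c), $g(z')\approx h^\circ e^{R\Lambda(z')}$. ∎

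For $x_1<x_0$, let $z_j$ be the midpoint of $\Sigma_j\cap\{x=x_1\}$. Define
$$S_{R,x_1}(A)=\Pi\big(m,[g(z_1)],\dots,[g(z_\ell)]\big).$$
Where it is defined, this is continuous in $(A,R,x_1)$ and $K$-equivariant.

**Proposition 9.** *Let $x_1$ stay in a compact interval $I\subset(-\infty,x_0)$. There is $x_2<x_0$, depending only on $\lambda$, $x_0$ and $I$, with the following property. For every admissible $A$, the point $p=S_{R,x_1}(A)$ is defined for large $R$ and is small, and $g_Ao\approx u_p$ on $x\le x_2$.*

*Proof.* Cover the part of $\bar\Sigma_0\cup\dots\cup\bar\Sigma_\ell$ with $x\in I$ by finitely many neighbourhoods $D$ from Proposition 8, with small elements $h_D$. The cover does not depend on the sequence.

The set $\Sigma_j\cap\{x\in I\}$ is connected. Apply Lemma 3(d) at fixed points of the overlaps and at $z_j$. It shows that the flags $h_DB_j$, for $D$ meeting this set, are all within $e^{-\varepsilon R}$ of $[g(z_j)]$. Here $\varepsilon>0$ does not depend on the sequence. Since $g(z_\ell)=mg(z_0)$ and $m$ is small, the same holds for $j=0$ with $m^{-1}[g(z_\ell)]$ in place of $[g(z_0)]$, after decreasing $\varepsilon$.

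The neighbourhoods of wall points supply the hypothesis of Lemma 4. So $p$ is defined and small. Its flags $F_j$ are within $e^{-\varepsilon'R}$ of the flags $h_DB_j$, where $\varepsilon'>0$ is again independent of the sequence.

Write $F_j=kh_DB_j$ with $k\in K$ and $k=1+O(e^{-\varepsilon'R})$. Conjugation by $e^{R\Lambda(z)}$ multiplies the error $h_D^{-1}kh_D-1$ by at most $e^{CR|\Lambda(z)|}$. Choose $x_2<\min I$ with $C|\Lambda|<\varepsilon'$ on $x\le x_2$. If $z\in\Sigma_j$ has $x\le x_2$, its ray later meets some $D$ at a point with $x\in I$. Then
$$g(z)\approx h_De^{R\Lambda(z)}\approx kh_De^{R\Lambda(z)}\approx h_je^{R\Lambda(z)},$$
where the last step is Lemma 3(a). Now use (3). ∎

## 5. From flags to arcs

Let $m$ be unipotent and $E=(2\pi i)^{-1}\log m$. Let $u:\mathbb R\to G/K$ be smooth, with $u(y+2\pi)=mu(y)$. Fix $x_2\le0$.

We use Iwasawa factorization of smooth loops [PS, Ch. 8]. It writes every smooth loop in $G$, uniquely and continuously, as $fk$. Here $k$ is a loop in $K$, and $f$ extends holomorphically to the disc with $f(0)\in\exp(\mathfrak a)U$. Apply it to a lift of the loop $e^{-E(x_2+iy)}u(y)$. This gives a unique
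$$g(z)=e^{Ez}f(e^z)\quad\text{with}\quad g(x_2+iy)o=u(y),\qquad b:=f(0)\in\exp(\mathfrak a)U.$$
Put $A_u=R^{-1}g^{-1}g'$. This is holomorphic on $|t|<e^{x_2}$, and
$$A_u(0)=R^{-1}\operatorname{Ad}(b^{-1})E,\qquad g=b\,g_{A_u}.$$
In particular, $\log m\in Z$ implies $A_u(0)\in Z$. If $u$ is the restriction of $g_Ao$ to $x=x_2$, then $A_u=A$.

**Proposition 10.** *Let $p=(m,F_\bullet)$ be small. Suppose that $u$ has speed $O(R)$ and that $u(y)\approx u_p(x_2+iy)$. Then $A=A_u$ is admissible on $x<x_2$, the element $b$ is small, and $go\approx u_p$.*

*Proof.* **Boundedness.** Write $A=A_{\mathfrak k}+A_{\mathfrak p}$ for the Cartan decomposition. On the boundary circle, $|\dot u|=R|A_{\mathfrak k}|$. For the Killing form, the mean value property gives
$$\int_0^{2\pi}\langle A,A\rangle\,dy=2\pi\langle A(0),A(0)\rangle=0.$$
Taking real parts shows that $A_{\mathfrak k}$ and $A_{\mathfrak p}$ have equal $L^2$ norms. Hence
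$$\int_0^{2\pi}|A|^2dy=2R^{-2}\int_0^{2\pi}|\dot u|^2dy=O(1).$$
So $A$ is locally bounded, and $|A|\le C(x_2-x)^{-1/2}$ near the boundary. Integrating gives, near the boundary,
$$\operatorname{dist}(g(x+iy)o,u(y))\le CR\sqrt{x_2-x}.\tag{7}$$
Together with Lemma 6 and $g=bg_A$, this gives $\operatorname{dist}(o,bo)=O(R)$. The proof of Lemma 6 used only boundedness of $A$ and nilpotence of $A(0)$.

**Comparison with the model.** The functions $R^{-1}\log\|g(z)^{-1}u_p(z)\|_V$ are well defined, nonnegative, $2\pi i$-periodic and locally equi-Lipschitz. Let $\phi$ be a subsequential limit.

By (3), $\phi$ is locally a limit of the subharmonic functions $R^{-1}\log\|g^{-1}h_je^{R\Lambda}\|$. It tends to $0$ at the boundary by (7), and it is bounded near the puncture by Lemma 6. The maximum principle gives $\phi=0$, that is, $go\approx u_p$. Consequently
$$\limsup R^{-1}\operatorname{dist}(o,bo)\le|\Lambda(z)|+Ce^{\eta x}$$
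for all $x\ll0$. So $b$ is small.

**The invariants.** Let $A_\infty$ be a subsequential limit of $A$. We use the stability of the top growth exponent of a constant linear system under uniformly small perturbations [Co, Lecture 4]. It shows that, for $\zeta\in\mathbb C$,
$$\lim_{\epsilon\to0^+}\ \limsup_R\ \frac1{\epsilon R}\log\|g(z)^{-1}g(z+\epsilon\zeta)\|_V$$
is the largest real part of an eigenvalue of $\zeta A_\infty(e^z)$ on $V$. Since $g\approx h_je^{R\Lambda}$, the same limit equals $\max_\nu\operatorname{Re}\nu(\zeta\lambda(z))$.

Let $\xi\in\mathfrak t$ be conjugate to the semisimple part of $A_\infty(e^z)$. Varying $V$ shows that $\operatorname{Re}\zeta\xi$ and $\operatorname{Re}\zeta\lambda(z)$ are $W$-conjugate for every $\zeta$. One element of $W$ works for two $\mathbb R$-independent values of $\zeta$. So $\xi\in W\lambda(z)$, and $\chi(A_\infty)=a$. ∎

## 6. Proof of Theorem A

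By Proposition 9, there are continuous $K$-invariant functions $x_1(A)$ and $R(A)>0$ on $J$ such that $S_{R,x_1(A)}(\iota A)$ is defined for all $R\ge R(A)$. Put $S(A)=S_{R(A),x_1(A)}(\iota A)$, and extend $S$ to $Y$ by truncation. This map is equivariant and has the stated monodromy.

The varieties $J(Z)$ and $X(Z)$ have the homotopy types of compact polyhedra. By Yoneda's lemma, it suffices to show that $S$ induces a bijection $[Q,J(Z)]\to[Q,X(Z)]$ for every compact polyhedron $Q$.

Under (2), the induced map sends $A:Q\to Y_r(Z)$ to the class of $S_{R,x_1}A$ for large $R$. By Proposition 9, this class is independent of $R$ and $x_1$. We omit $x_1$ from the notation.

**Surjectivity.** Let $p:Q\to X(Z)$ be given. It is a small family. Apply Proposition 10 to the restriction of $u_p$ to $x=0$. This gives an admissible family $A_R$, with $A_R(0)\in Z$ and $g_{A_R}\approx b^{-1}h_je^{R\Lambda}$ on $\Omega_j$.

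By Lemma 3(d), the flags $[g_{A_R}(z_j)]$ are exponentially close to $b^{-1}F_j$. Join them by shortest geodesics in $\mathcal B$. By Lemma 4, we may apply $\Pi$ along these paths. This gives a homotopy $S_RA_R\simeq b^{-1}p$ in $X(Z)$. Contracting $b$ in $\exp(\mathfrak a)U$ gives $b^{-1}p\simeq p$.

Lemma 5 deforms $A_R$, through an admissible family, to $A'_R:Q\to Y_r(Z)$. So $S_RA'_R\simeq p$ for large $R$. Proposition 9 also shows that, when $R$ is large, $S_{R'}A'_R$ is defined for every $R'\ge R$. Hence the class of $A'_R$ maps to the class of $p$.

**Injectivity.** Suppose $A^0,A^1:Q\to Y_r(Z)$ have the same image. For each large $R$, choose a homotopy $p_R$ in $X(Z)$ from $S_RA^0$ to $S_RA^1$. Its two ends are small by Proposition 9.

By Hardt's semialgebraic triviality theorem, $X(Z)$ retracts onto $\{|p|\le L\}$ for every sufficiently large $L$. Composing with such a retraction, we may assume that the whole family $p_R$ is small.

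Take $x_2$ from Proposition 9. On the line $x=x_2$, concatenate three homotopies:

1. the pointwise geodesic homotopy from $g_{A^0}o$ to $u_{S_RA^0}$;
2. the homotopy $u_{p_R}$;
3. the pointwise geodesic homotopy from $u_{S_RA^1}$ to $g_{A^1}o$.

By Proposition 9 and convexity of distance, this family satisfies the hypotheses of Proposition 10. So $u\mapsto A_u$ turns it into an admissible homotopy from $A^0$ to $A^1$, with values at $0$ in $Z$. Lemma 5 moves this homotopy into $Y_{r'}(Z)$ for some $r'$, without changing its ends. ∎

## 7. Applications

### Proof of Theorem B

Replacing $a$ by a long truncation as in (1) changes neither the affine Springer fibres nor the centralizer. So we may assume that $\gamma$ is convergent. Let
$$\mathcal P=\{g\in G(\mathbb C((t))):\operatorname{Ad}(g^{-1})\gamma\in\mathfrak g[[t]]\}.$$
Then $\mathrm{Gr}_\gamma=\mathcal P/G[[t]]\simeq\mathcal P_{hK}$. Likewise $\mathrm{Fl}_\gamma\simeq\mathcal P(\mathfrak n)_{hT_c}$, where $\mathcal P(\mathfrak n)$ is the preimage of $Y(\mathfrak n)$.

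The map $\mathcal P\to Y$ is a principal $L_\gamma$-bundle. To see this, use [BČ, Theorem 4.2.14]: for a seminormal strictly Henselian local $\mathbb C$-algebra $\mathcal R$, regular semisimple elements of $\mathfrak g(\mathcal R((t)))$ with equal invariants are conjugate. Apply it to the ring of germs of continuous functions at a point of $Y$. Hensel's lemma for the smooth affine scheme of conjugators needs only finitely many coefficients of the resulting conjugator. It therefore gives a continuous section on a single neighbourhood.

(i) Theorem A now gives
$$(\mathrm{Gr}_\gamma)_{hL_\gamma}\simeq Y_{hK}\simeq X_{hG},\qquad(\mathrm{Fl}_\gamma)_{hL_\gamma}\simeq Y(\mathfrak n)_{hT_c}\simeq X(\mathfrak n)_{hT_c}\simeq\tilde X_{hG}.$$
Both Springer actions are pulled back from the Springer sheaf on $\mathcal N$. That sheaf and its $W$-action are equivariant under scaling, so $S$ intertwines the two actions.

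(ii) Work on a line $x=\text{const}\ll0$. Let $\mathcal T$ be the group of continuous maps $\tau:\mathbb R\to T$ with $\tau(y+2\pi)=w\tau(y)$. Let $\hat X$ be the space of pairs $(p,c)$, where $p\in X$ and $c:\mathbb R\to G$ is continuous, with
$$c(y+2\pi)=m\,c(y)\dot w^{-1},\qquad c(y)B_j=F_j\quad(y_j\le y\le y_{j+1}).$$
The bundle $\hat X/\mathcal T\to X$ has contractible fibres, because $B_j/T$ and $(B_{j-1}\cap B_j)/T$ are affine spaces. It has the equivariant section given by
$$\operatorname{Ad}(c)\lambda=\xi_p:=(1-\theta)\operatorname{Ad}(h_j)\lambda+\theta\operatorname{Ad}(h_{j+1})\lambda\quad\text{on }\bar\Sigma_j.$$

We claim that $\mathcal P$ and $\hat X$ are linked by equivariant weak equivalences, also over $\mathfrak n$. Restrict $\mathcal P$ along $\iota$ to the intersection of $J$ with a large ball. There Hensel's lemma gives convergent local sections. So $\mathcal P$ reduces to the bundle of conjugators that are holomorphic on a fixed punctured disc and meromorphic at $0$.

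Restriction to a circle maps this bundle to the $\mathcal T$-bundle of continuous $c$ with
$$\operatorname{Ad}(c)\lambda=A,\qquad c(y+2\pi)=c(y)\dot w^{-1}.$$
The formal, meromorphic and continuous structure groups are weakly equivalent. Indeed, expanding logarithms in Fourier series shows that each is the product of a vector space and the same subgroup, whose elements have the form $\tau_0e^{z\nu}$.

By Proposition 9 and Lemma 7(b), $\operatorname{Ad}(g_A^{-1})\xi_{S_RA}\to A$ uniformly on a small circle. Nearby conjugate regular semisimple elements are conjugate by $\exp\zeta$ for a unique $\zeta\in[\mathfrak g,A]$ close to $0$. Multiplication by $g_A\exp\zeta$ therefore identifies our $\mathcal T$-bundle with the pullback under $S_R$ of the part of $\hat X$ over the section $\xi_p$. With Theorem A, this proves the claim. Thus
$$\mathrm{Gr}_\gamma\simeq\hat X_{hK},\qquad\mathrm{Fl}_\gamma\simeq\hat X(\mathfrak n)_{hT_c}.$$

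Finally, the series $\lambda$ with given $w$ and given $k_\alpha$ form the complement of finitely many hyperplanes in a complex vector space. So two convergent members can be joined by a path. For $x\ll0$, every $\arg\alpha\Lambda$ increases with $y$ all along this path.

A small change of the path parameter, or of $x$, then only subdivides steps of the gallery $(B_j)$ into minimal galleries. The new intermediate flags are uniquely determined, so $X$ is unchanged. The map $c$ may be taken constant across each subdivided step, so $\hat X$ changes only by an equivariant weak equivalence over $X$. ∎

### Proof of Theorem C

The fibre of $X$ over $m$ is nonempty exactly when $m$ is conjugate into $Bw_1B\cdots Bw_\ell B$. Theorem A, applied to all orbit closures, gives the first statement.

The remaining argument is in the spirit of [HN] and [Du]. Let $w$ be elliptic, and let $\mathfrak t_k$ be its $e^{2\pi ik/d}$-eigenspace. By hypothesis, $k_\alpha$ is the least $k\ge1$ with $\alpha|_{\mathfrak t_k}\ne0$. Since $\alpha$ is real and $\mathfrak t_0=0$, we have $k_\alpha\le d/2$. So the limiting positions of the walls of $\alpha$ are at least $2\pi$ apart.

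Start the period away from all limiting positions. Then the gallery crosses each root hyperplane at most once. Hence the product of cells is $Bw'B$, with $w'$ conjugate to $w$. Counting crossings over $d$ periods gives
$$d\cdot l(w')=\sum_{\alpha>0}2k_\alpha.$$

For any regular $v\in\mathfrak a$, the function $j\mapsto\alpha(w^jv)$ on $\mathbb Z/d$ has no Fourier modes with $|k|<k_\alpha$. It therefore changes sign at least $2k_\alpha$ times. Otherwise a trigonometric polynomial of degree $<k_\alpha$ would have the same signs and yet be orthogonal to it. Summing over $\alpha>0$ shows that at least $l(w')$ hyperplanes separate $v$ from $wv$. So $w'$ has minimal length in its class. ∎

### Proof of Theorem D

Let $\gamma$ be the companion matrix of a traceless Weierstrass polynomial of degree $d$ for $C_0$, and take $G=PGL_d$. Each component of $\mathrm{Gr}_\gamma$ is homeomorphic to $\bar J$ [La]. The group $L_\gamma=\mathbb C((t^{1/d}))^\times/\mathbb C((t))^\times$ has contractible identity component, and its component group permutes the $d$ components simply transitively. So $\bar J\simeq Y_{hK}$.

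Multiplication by $t$ identifies $Y$ with the space $Y(0)$ for $t\gamma$. The braid of $t\gamma$ is $\beta\tilde w_0^2$. Theorem A gives $\bar J\simeq X(0)_{hG}$ for this braid. Fixing a pair of opposite flags identifies $[X(0)/G]$ with $[\mathcal V/T]$. Here $\mathcal V$ is the usual smooth braid variety of chains of type $\beta\tilde w_0$ between two fixed opposite flags.

Since $\beta$ closes to a knot, $T$ acts freely on $\mathcal V$ [GKS, §4.1]. Thus $\bar J\simeq\mathcal V/T=\mathcal M$. This variety has dimension $l(\beta)-d+1=2\delta$, where $\delta\ge1$ is the delta invariant of $C_0$.

Let $C$ be the rational curve defining $\bar J$, and let $\infty$ be a smooth point of $C$. Write $P_s$ for Poincaré polynomials, and put $\mathcal Z=\sum q^is^k\dim\operatorname{Gr}^P_iH^k(\bar J)$. We use four known results.

1. *Macdonald formula* [MY, MS]. One has $\sum_lq^lP_s(C^{[l]})=\mathcal Z/((1-q)(1-qs^2))$. Also $\operatorname{Gr}^P_iH^k=0$ for $i>k$.
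2. *Rennemo* [Re]. The Gysin operator on $\bigoplus_lH_*(C^{[l]})$ for the divisors $C^{[l-1]}+\infty$ has commutator $1$ with another operator. Being locally nilpotent, it is therefore surjective.
3. *Yuan* [Yua]. The filtration $P$ is opposite to the Jacobson–Morozov filtration, centred at $\delta$, of cup product with the theta class.
4. *Curious Lefschetz* [GLSS], building on work of Lam–Speyer and Mellit. A type A braid Richardson variety of dimension $2e$ has mixed Tate cohomology. It has a class $\omega\in H^2$ of Hodge type $(2,2)$ all of whose Jordan strings are centred at Hodge degree $e$.

By (2), the Gysin sequences split into short exact sequences. So the generating series of the $(C\setminus\infty)^{[l]}$ is $\mathcal Z/(1-q)$. The curve $C\setminus\infty$ is homeomorphic to $\mathbb A^1$, with the singular point at $0$. The Hilbert–Chow map is proper, and its direct image is locally constant along scaling orbits in $\operatorname{Sym}^l\mathbb A^1$. Hence $H^*((C\setminus\infty)^{[l]})=H^*(C_0^{[l]})$, and
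$$\sum_lq^lP_s(C_0^{[l]})=\mathcal Z/(1-q).\tag{8}$$
The spaces $C_0^{[0]}$ and $C_0^{[1]}$ are points, and $C_0^{[2]}$ is $\mathbb P^1$. So $\mathcal Z=1+q^2s^2+O(q^3)$. Therefore $b_1(\mathcal M)=0$ and $b_2(\mathcal M)=1$.

The formal monodromy map $\mathcal V\to T$ is equivariant for the isogeny $\tau\mapsto\tau\,w(\tau)^{-1}$, where $w$ is a $d$-cycle. Hence $H^*(\mathcal V)=H^*(\mathcal M)\otimes H^*(T)$. Apply (4) to whichever of $\mathcal V$ and $\mathcal V\times\mathbb C^\times$ has even dimension; both are braid Richardson varieties. Its cohomology is $H^*(\mathcal M)\otimes H^*((\mathbb C^\times)^{2k})$ for some $k$.

Since $b_1(\mathcal M)=0$, the class $\omega$ splits as $\omega_1\otimes1+1\otimes\omega_2$. Centres of Jordan strings add under tensor product. So all strings of $\omega_1$ have one centre, all strings of $\omega_2$ have one centre, and the two centres sum to $\delta+k$. The centre for $\omega_2$ is $k$, by the symmetry of the Betti numbers of a torus. Hence the centre for $\omega_1$ is $\delta$.

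In particular $\omega_1\ne0$. Since $b_2=1$, it corresponds to a nonzero multiple of the theta class. Thus the grading of $H^*(\mathcal M)$ by Hodge degree splits the Jacobson–Morozov filtration in (3). This gives $\dim\operatorname{Gr}^W_{2i}H^k(\mathcal M)=\dim\operatorname{Gr}^P_iH^k(\bar J)$. Equation (8) finishes the proof. ∎
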